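\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\dimo}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill {\bf q.e.d.}\medskip}
\newtheorem{teorema}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}

\begin{document}
\title{Monogenic solutions of small divisor problems:\\ one Taylor series determines the function}
\author{Claude}
\date{Autonomous unpublished manuscript}
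\maketitle

\begin{abstract}
The solutions of small divisor problems with one frequency depend on that frequency as monogenic functions in the sense of Borel. Herman asked whether such a solution is determined by its Taylor series at a diophantine point, and expected that it is not. We prove that it is. The spaces of monogenic functions attached to the sublevel sets of the Brjuno function are quasianalytic at every Brjuno point, and the Taylor series there can be summed by an explicit linear method. This applies to the linearization of holomorphic germs and of circle diffeomorphisms, and to the invariant curves of area-preserving maps. We deduce that, for any analytic circle diffeomorphism $f$ with diophantine rotation number, the asymptotic expansion of $t\mapsto\rot(f+t)$ at $t=0$ determines this function on the whole real line. We also deduce that the Birkhoff normal form at a Brjuno elliptic point with twist determines exactly the areas enclosed by the nearby KAM curves.
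\end{abstract}

\section{Introduction}

Fix a holomorphic germ $F(z)=z+O(z^2)$ and let $H_\lambda(z)=z+O(z^2)$ be the series which solves
$$\lambda F(H_\lambda(z))=H_\lambda(\lambda z).$$
Its coefficients are rational in $\lambda$, with poles at the roots of unity. The series converges if $|\lambda|\neq1$. It also converges if $\lambda=e^{2\pi i\alpha}$ and $\alpha$ is a {\em Brjuno number}, that is, if
$$\cB(\alpha):=\sum_{n\ge0}\frac{\log a_{n+1}}{q_n}<+\infty .$$
Here $\alpha=[a_0,a_1,\dots]$ has convergents $p_n/q_n$, and $\cB=+\infty$ on $\Q$. The function $\cB$ is lower semicontinuous \cite[Lemma 3]{CM}. We fix $\kappa\in\,]0,1[$ and, for $M>0$, we set
$$E_M:=\{x\in\R:\cB(x)\le M\},\qquad d_M(x):=\dist(x,E_M),\qquad K_M:=\{x+iy:\ |y|\ge\kappa\,d_M(x)\}.$$
Carminati and Marmi \cite{CM} proved that $\lambda\mapsto H_\lambda$ is ${\cal C}^1$-holomorphic (complex differentiable in Whitney's sense) on each of the compact sets $C_M:=\exp(2\pi iK_M)\cup\{0,\infty\}$. It is therefore a monogenic function in the sense of Borel \cite{Bo}. They also proved that it has an asymptotic expansion at each Brjuno point, of Gevrey type at the diophantine ones.

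Borel wanted a monogenic function to be determined by its Taylor series at one point, as an analytic function is. This property is called {\em quasianalyticity} at the point. Kolmogorov \cite{Ko} suggested that Borel's functions describe the dependence on parameters in small divisor problems. For circle diffeomorphisms this was investigated by Arnol'd \cite{Ar}, proved by Herman \cite{He} under a diophantine condition, and extended to Brjuno numbers by Risler \cite{Ri}. Herman \cite[III.16]{He} then asked whether the solution is determined by its Taylor series at a diophantine point.

He expected a negative answer, and later work pointed the same way. Marmi and Sauzin \cite{MS1} showed that, at quadratic irrationals, even the solution of the linearized problem lies outside the classical quasianalytic Carleman classes. Garay and van Straten \cite{GS} observed that the monogenic spaces attached to diophantine conditions are not quasianalytic. The positive result of \cite{MS2} requires either the values of the function on a set of positive length or its Taylor series at a point off the unit circle. For results of this kind on invariant curves and Mather's $\beta$-function see \cite{CMS,CMSS}, and \cite{FKT} for billiard-like maps. The question at a point of the circle is left open in \cite{MS2}. It also comes up in \cite[Appendix B]{CM} and, for Birkhoff normal forms, in \cite[\S1.1]{Kr}.

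We shall show that the answer is positive, at every Brjuno point. Given $\alpha$, put
$$\Sigma_r:=\{x+iy:\ |x-\alpha|\le r,\ |y|\le r\},\qquad K_{M,r}:=K_M\cap\Sigma_r .$$
Let $\cO(K_{M,r})$ be the algebra of continuous functions on $K_{M,r}$ which are holomorphic in its interior, with the supremum norm $\|\cdot\|$.

\medskip
\noindent{\bf Theorem A} (Quasianalyticity and summation) {\em Let $\cB(\alpha)<M$ and $r>0$. There are two open disks $\Delta^\pm\subset K_{M,r}$, tangent to $\R$ at $\alpha$ from opposite sides, in which every $\phi\in\cO(K_{M,r})$ has an asymptotic expansion $\sum_{j\geq0}c_j(\omega-\alpha)^j$. Moreover:
\begin{enumerate}
\item[(a)] if all the $c_j$ vanish, then $\phi$ vanishes identically on $K_{M,r}$;
\item[(b)] for each $\omega\in\Delta^+\cup\Delta^-$ there are $C,a>0$ and complex numbers $w_{N,j}$, all independent of $\phi$, such that
$$\Big|\phi(\omega)-\sum_{j<N}w_{N,j}\,c_j\Big|\le CN^{-a}\|\phi\|\qquad\forall N\ge1 .$$
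\end{enumerate}}

It follows that the space of monogenic functions of \cite{CM} is quasianalytic at every point of its domain (Corollary \ref{monogenic}). We shall also prove that the conjugacies of circle diffeomorphisms belong to $\cO(K_{M,r})$ for suitable $M$ and $r$ (Theorem \ref{kam}). This answers Herman's question in its original setting.

The next two theorems involve only real dynamics. We identify an orientation preserving circle diffeomorphism with a lift to $\R$, and we write $\rot$ for the rotation number.

\medskip
\noindent{\bf Theorem B} (Rotation numbers) {\em Let $f$ be a real-analytic circle diffeomorphism which is analytically conjugate to the rotation by a Brjuno number. Then $t\mapsto\rot(f+t)$ has an asymptotic expansion at $t=0$, and:
\begin{enumerate}
\item[(a)] if $g$ is another such diffeomorphism and $\rot(f+t)-\rot(g+t)=O(t^N)$ for every $N$, then
$$\rot(f+t)=\rot(g+t)\qquad\forall t\in\R;$$
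\item[(b)] if the expansion converges, its sum is $\rot(f+t)$ for small $t$. It diverges whenever $f$ is entire and is not a translation.
\end{enumerate}}

No smallness is assumed. The conjugacy exists as soon as $\rot(f)$ is diophantine, by the Herman--Yoccoz theorem \cite{Yo}. Thus one Taylor series determines every plateau of the devil's staircase.

Consider now a real-analytic map $\Phi$ which preserves area and orientation, in one of two situations:
\begin{itemize}
\item[--] $\Phi$ is defined near an elliptic fixed point in $\R^2$ with rotation number $\alpha$;
\item[--] $\Phi$ is defined near the circle $I=0$ of $\R/\Z\times\R$, and $\Phi(x,0)=(x+\alpha,0)$.
\end{itemize}
If $\alpha$ is a Brjuno number, $\Phi$ is formally conjugate to its Birkhoff normal form
$$(x,I)\mapsto(x+\Omega(I),I),\qquad \Omega(I)=\alpha+bI+\cdots\in\R[[I]].$$
In the first case $(x,I)$ are polar coordinates, $z=\sqrt{I/\pi}\,e^{2\pi ix}$. In both cases the {\em area} of an invariant curve is the integral $\oint I\,dx$ along it.

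\medskip
\noindent{\bf Theorem C} (Birkhoff normal forms) {\em Let $\Phi_1,\Phi_2$ be two such maps with the same formal series $\Omega$, where $\alpha$ is a Brjuno number and $b\ne0$. There are $M>\cB(\alpha)$ and $r>0$ with the following property. Let $\omega\in E_M$ with $0<|\omega-\alpha|\le r$, and with $(\omega-\alpha)/b>0$ in the case of a fixed point. Then each $\Phi_i$ has an analytic invariant curve of rotation number $\omega$, and the two curves have the same area.}
\medskip

The set $E_M$ has density one at $\alpha$ (Lemma \ref{star}). Truncating the normal form gives these areas only approximately, whereas the proof shows that they are given exactly by the monogenic sum of the series $\Omega^{-1}$. We make no claim about the remaining rotation numbers, or about problems with several frequencies.

Theorem A rests on a count. The hole of $K_M$ at $p/q$ is, roughly, exponentially small in $q$. In Cauchy's formula on $\Sigma_R$, the growth of $(\omega-\alpha)^{-N}$ on this hole can be offset by a zero of order about $N/q$ at $p/q$, and no zero is needed if $q\gg N$. The convergents of $\alpha$ then require $N$ times a tail of the Brjuno series, and the other rationals require about $N^2R$ zeros. For $R$ a small multiple of $1/N$ the total is a small fraction of $N$. So $N$ coefficients give $\phi$ with an exponentially small error at distance about $1/N$ from $\alpha$, and this is just enough to apply Carleman's formula \cite{Ca} in a tangent disk. Clearing denominators is a classical device in the theory of Borel series. The propagation of smallness between exponentially small resonant holes was used by Krikorian \cite{Kr} to estimate the measure of the set of invariant curves.

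The paper is organized as follows. Section \ref{geometry} describes $K_M$ near $\alpha$ and contains the count. Theorem A is proved in Section \ref{qa}. In Section \ref{nonlinear} we solve the two nonlinear problems for all frequencies in $K_{M,r}$, and in Section \ref{rigidity} we deduce Theorems B and C. The facts (A1)--(A6) on continued fractions which we use are listed in the Appendix.

\section{The sublevel sets near a Brjuno point}\label{geometry}

In this section and the next, $\alpha$, $M>\cB(\alpha)$ and $r$ are fixed, and
$$\eta:=(M-\cB(\alpha))/72 .$$
For $\xi\in\Q$ let $q=q(\xi)$ be its reduced denominator and let $\delta(\xi):=|\xi-\alpha|$. We call $\xi$ {\em principal} if it is a convergent of $\alpha$. By (A1), (A2) and (A4),
\begin{equation}\label{arith}
\sum_{\xi\ \rm principal}\frac{\log(1/\delta(\xi))}{q(\xi)}<+\infty,\qquad\qquad
\delta(\xi)\ge\frac1{2q(\xi)^2}\quad\mbox{if $\xi$ is not principal.}
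\end{equation}
We shall cover the complement of $K_M$ by disks adapted to an integer $N\ge1$. Set
$$\ell_N(\xi):=\begin{cases}\eta q&\mbox{if $\xi$ is principal,}\\
\eta q\,\big(q^{-1/2}+\min(q/N,N/q)^{1/2}\big)&\mbox{otherwise,}\end{cases}
\qquad\quad \rho_N(\xi):=e^{-\ell_N(\xi)} .$$
Then $\rho_N\le\bar\rho$, where $\bar\rho(\xi):=e^{-\eta q}$ if $\xi$ is principal and $\bar\rho(\xi):=e^{-\eta\sqrt q}$ otherwise. At most $q$ rationals of denominator $q$ satisfy $\delta<1/2$, so \eqref{arith} gives
\begin{equation}\label{moments}
\sum_{\delta(\xi)<1/2}\bar\rho(\xi)^{1/2}\,\delta(\xi)^{-k}<+\infty\qquad\forall k\ge0 .
\end{equation}
We fix $q_*\ge3$ so large that the set $\cQ:=\{\xi\in\Q:\delta(\xi)<1/2,\ q(\xi)\ge q_*\}$ satisfies
\begin{equation}\label{small}
\sum_{\xi\in\cQ}\bar\rho(\xi)^{1/2}\,\delta(\xi)^{-2}\le\frac1{10} .
\end{equation}
We write $D(\xi,\rho)$ for the open disk of center $\xi$ and radius $\rho$.

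\begin{lemma}\label{cover}
There is $r_*\in\,]0,\min(r,1/8)]$ such that the following holds for all $N\ge1$. If $x+iy\in\Sigma_{r_*}$, $x\notin E_M$ and $|y|\le d_M(x)$, then $x+iy\in D(\xi,\rho_N(\xi))$ for some $\xi\in\cQ$.
\end{lemma}

\dimo We first show that, if $r_*$ is small, every real $x\notin E_M$ with $|x-\alpha|\le2r_*$ satisfies
\begin{equation}\label{realcover}
|x-\xi|<\rho_N(\xi)^3\qquad\mbox{for some }\xi\in\cQ .
\end{equation}
If $x$ is rational, take $\xi=x$. Otherwise let $a_n$ be the partial quotients and $\xi_n=p_n/q_n$ the convergents of $x$. Let $k$ be the largest index such that $a_0,\dots,a_k$ are also the first partial quotients of $\alpha$. If $r_*$ is small, then $\xi_n\in\cQ$ for all $n\ge k$, by (A6) and (A2). The terms of index $n<k$ in $\cB(x)$ and $\cB(\alpha)$ coincide, hence
$$\sum_{n\ge k}\frac{\log a_{n+1}}{q_n}>M-\cB(\alpha)=72\eta .$$
By (A5), at most three of the $\xi_n$ with $n\ge k$ are principal. Since $q_{n+2}\ge2q_n$,
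$$\sum_n\big(q_n^{-1/2}+\min(q_n/N,N/q_n)^{1/2}\big)\le\frac{6}{1-2^{-1/2}}<21 .$$
Thus $\sum_{n\ge k}\ell_N(\xi_n)/q_n\le24\eta$, and so $\log a_{n+1}>3\ell_N(\xi_n)$ for some $n\ge k$. As $|x-\xi_n|<1/a_{n+1}$, this proves \eqref{realcover}, and with it the case $y=0$.

If $y\neq0$, the interval $J=\,]x-|y|,x+|y|[$ misses $E_M$, so it is covered by the intervals \eqref{realcover}. If all those which meet $J$ had $\rho_N\le2|y|$, then \eqref{small} would give
$$2|y|\le\sum2\rho_N^3\le4|y|\sum\rho_N^2<2|y| .$$
So one of them has $\rho_N(\xi)>2|y|$, and then $|x+iy-\xi|\le\sqrt2\,|y|+\rho_N(\xi)^3<\rho_N(\xi)$. \qed

The asymptotic expansions will be valid on the set
$$K^*:=\Sigma_{r_*}\setminus\bigcup_{\xi\in\cQ}D\big(\xi,2\bar\rho(\xi)^{1/2}\big).$$
We also set $h:=r_*/2$ and $\Delta^\pm:=D(\alpha\pm ih,h)$.

\begin{lemma}\label{star}
\begin{enumerate}
\item[(i)] $K^*\subset K_M$, and $|y|>d_M(x)$ at every non-real point $x+iy$ of $K^*$.
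\item[(ii)] $K^*$ contains the closures of $\Delta^+$ and $\Delta^-$.
\item[(iii)] The measure of $[\alpha-t,\alpha+t]\setminus K^*$ is $O(t^k)$ as $t\to0^+$, for every $k$.
\end{enumerate}
\end{lemma}

\dimo (i) follows from Lemma \ref{cover}. The distance from $\xi\in\cQ$ to $\Delta^\pm$ is $\sqrt{h^2+\delta^2}-h\ge\delta^2$, while $2\bar\rho^{1/2}\le\delta^2/5$ by \eqref{small}. This gives (ii). A removed disk which meets $[\alpha-t,\alpha+t]$ has $\delta(\xi)\le2t$, so (iii) follows from \eqref{moments}. \qed

For $N\ge1$ and $0<R\le r_*$, let $\cQ_R:=\{\xi\in\cQ:\delta(\xi)\le2R\}$ and
\begin{equation}\label{mult}
m(\xi):=\left\lfloor\frac{2N\log(2R/\delta(\xi))}{\ell_N(\xi)}\right\rfloor,\qquad\xi\in\cQ_R .
\end{equation}
The next lemma is the count announced in the Introduction. The integer part is essential: without it the sum would diverge.

\begin{lemma}\label{count}
There is $\gamma>0$ such that, for all large $N$ and $R=\gamma/N$,
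$$\sum_{\xi\in\cQ_R}m(\xi)\le N/40 .$$
\end{lemma}

\dimo The principal $\xi$ contribute at most $(2N/\eta)\sum\log(1/\delta)/q$, where the sum runs over the principal points of $\cQ_R$. By \eqref{arith} this is at most $N/80$ when $R$ is small.

We group the other $\xi$ according to the integer $j\ge1$ and the power of two $Q$ for which
$$2Re^{-j}<\delta(\xi)\le t_j:=2Re^{1-j},\qquad Q\le q(\xi)<2Q .$$
Two points of a group are at least $1/(4Q^2)$ apart, so the group has at most $8Q^2t_j+1$ points. If it is not empty, then $8Q^2t_j\ge1$ by \eqref{arith}. Hence it has at most $16Q^2t_j$ points. Each of them satisfies
$$m(\xi)\le\frac{2Nj}{\ell_N(\xi)},\qquad \ell_N(\xi)\ge\eta\min\big(Q^{3/2}N^{-1/2},\,Q^{1/2}N^{1/2}\big).$$
Let $C$ denote constants which depend only on $\eta$. For fixed $j$, the groups with $Q\le N$ contribute at most
$$CNRje^{-j}\sum_{Q\le N}Q^{1/2}N^{1/2}\le CN^2Rje^{-j}.$$
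If $Q>N$, then $m(\xi)=0$ unless $Q\le4Nj^2/\eta^2$. So these groups contribute at most
$$CNRje^{-j}\sum_{Q\le4Nj^2/\eta^2}Q^{3/2}N^{-1/2}\le CN^2Rj^4e^{-j}.$$
The sum over $j$ is at most $CN^2R=C\gamma N$, which is at most $N/80$ for small $\gamma$. \qed

\section{Quasianalyticity and summation}\label{qa}

In Sections \ref{expansions}--\ref{proofA} we translate all points and sets by $-\alpha$. Thus $\alpha$ becomes the origin, $|\xi|=\delta(\xi)$, and the variable is $z=\omega-\alpha$. We fix $\phi\in\cO(K_{M,r})$.

\subsection{Asymptotic expansions}\label{expansions}

For $R\le r$ the interior of $K_{M,R}$ consists of the two Jordan domains
$$\{|x|<R,\ \kappa d_M(x)<\pm y<R\},$$
and their boundaries are rectifiable. Add the two Cauchy formulas. The real parts of the two boundaries coincide and have opposite orientations, so their contributions cancel. For $z$ in the interior of $K_{M,R}$ we get
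\begin{equation}\label{cauchy}
\phi(z)=\int\frac{d\mu_R(\zeta)}{\zeta-z},\qquad\mbox{where}\quad d\mu_R:=\frac{\phi(\zeta)\,d\zeta}{2\pi i}\quad\mbox{on}\quad\Gamma_R:=\partial K_{M,R}\setminus\R .
\end{equation}
Assume $R\le r_*$ and let $\Gamma_R':=\Gamma_R\setminus\partial\Sigma_R$. This set lies on the graphs $y=\pm\kappa d_M(x)$, so its length inside any disk of radius $\rho$ is at most $6\rho$. By \eqref{small} we have $\rho_N(\xi)\le\delta(\xi)/2$, so only the disks $D(\xi,\rho_N(\xi))$ with $\xi\in\cQ_R$ can meet $\Sigma_R$. By Lemma \ref{cover} these disks cover $\Gamma_R'$, for every $N$.

\begin{lemma}\label{asym}
For $R\le r_*$ the integrals $c_j:=\int\zeta^{-j-1}d\mu_R(\zeta)$ converge absolutely and do not depend on $R$. For every $k$,
$$\phi(z)=\sum_{j<k}c_jz^j+O(z^k)\qquad\mbox{as }z\to0\mbox{ in }K^* .$$
\end{lemma}

\dimo The disks $D(\xi,\bar\rho(\xi))$ cover $\Gamma_R'$, and $|\zeta|\ge\delta(\xi)/2$ on each of them. So the integrals converge by \eqref{moments}. If $z\in K^*\cap\Sigma_{R/2}$ is not real, \eqref{cauchy} gives
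$$\phi(z)-\sum_{j<k}c_jz^j=z^k\int\frac{d\mu_R(\zeta)}{\zeta^k(\zeta-z)} .$$
On $D(\xi,\bar\rho(\xi))$ we have $|\zeta-z|\ge\bar\rho(\xi)^{1/2}$. By \eqref{moments} again, the last integral is bounded independently of $z$. The estimate extends by continuity to real $z\in K^*$, because $z+iy\in K^*$ for small $y$. Finally, the coefficients of an asymptotic expansion are unique, so they do not depend on $R$. \qed

\subsection{Rational approximation}

Let $N$ be large, let $R=\gamma/N$ as in Lemma \ref{count}, and set
$$P_N(z):=\prod_{\xi\in\cQ_R}\Big(\frac{z-\xi}{4R}\Big)^{m(\xi)},\qquad W_N(z):=\Big(\frac Rz\Big)^NP_N(z).$$
The polynomial $P_N$ has degree at most $N/40$. Define
$$\Pi_N:=\frac1{P_N}\Big[P_N\sum_jc_jz^j\Big]_{<N},$$
where the bracket keeps the terms of degree less than $N$. This rational function depends linearly on $c_0,\dots,c_{N-1}$, and on no other information about $\phi$.

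\begin{prop}\label{approx}
There is $N_0$ such that, for each $N\ge N_0$, there is a measurable set $Y_N\subset\partial\Delta^+\cap\{R/16\le\Re z\le R/8\}$ of length at least $R/32$ on which
$$|\phi-\Pi_N|\le e^{-N/2}\|\phi\| .$$
Neither $N_0$ nor $Y_N$ depends on $\phi$.
\end{prop}

\dimo Write $W_N=\sum_{k=0}^Nb_kz^{-k}$. Since
$$\frac{z^{-k}-\zeta^{-k}}{\zeta-z}=\sum_{j<k}z^{j-k}\zeta^{-j-1},$$
we have
$$\int\frac{W_N(z)-W_N(\zeta)}{\zeta-z}\,d\mu_R(\zeta)=\sum_kb_k\sum_{j<k}c_jz^{j-k}=W_N(z)\Pi_N(z).$$
Together with \eqref{cauchy} this gives
\begin{equation}\label{error}
\phi(z)-\Pi_N(z)=\frac1{W_N(z)}\int\frac{W_N(\zeta)}{\zeta-z}\,d\mu_R(\zeta).
\end{equation}

{\em Upper bound for $W_N$ on $\Gamma_R$.} Each factor of $P_N$ has modulus at most $1$ on $\Sigma_R$. Hence $|W_N|\le1$ on $\partial\Sigma_R$. Let $\xi\in\cQ_R$ and write $\rho=\rho_N(\xi)$, $\delta=\delta(\xi)$, $m=m(\xi)$. By \eqref{small}, $\rho^{1/2}\le\delta\le2R$, so $\rho/(4R)\le\rho^{1/2}$. On $D(\xi,\rho)\cap\Sigma_R$ we therefore have
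$$\rho\,|W_N|\le\rho^{1/2}\,\Big(\frac{2R}{\delta}\Big)^N\rho^{(m+1)/2}\le\rho^{1/2},$$
where the last inequality comes from \eqref{mult}. Consequently
\begin{equation}\label{upper}
\int|W_N|\,d|\mu_R|\le\frac{\|\phi\|}{2\pi}\Big(8R+6\sum_{\xi\in\cQ}\bar\rho(\xi)^{1/2}\Big)\le\|\phi\| .
\end{equation}

{\em Lower bound for $W_N$.} For $\xi\in\cQ_R$ the function $\log(4R/|x-\xi|)$ is positive on the interval $[R/16,R/8]$, and its mean there is at most $1+\log128<6$. By Markov's inequality, on a subset $X$ of this interval of measure at least $R/32$ we have
$$-\log|P_N(x)|\le12\deg P_N\le3N/10 .$$
Let $Y_N$ be the set of points $z=x+iy$ of the lower half of $\partial\Delta^+$ with $x\in X$. They satisfy $x^2\le y\le x$, and so $|z|\le R/4$. The zeros of $P_N$ are real, hence $|P_N(z)|\ge|P_N(x)|$ and
\begin{equation}\label{lower}
|W_N(z)|\ge4^Ne^{-3N/10}\ge e^N,\qquad z\in Y_N .
\end{equation}

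{\em Distance from $Y_N$ to $\Gamma_R$.} Let $z=x+iy\in Y_N$. Its distance to $\partial\Sigma_R$ is at least $R/2$. If $\zeta=x'+iy'\in\Gamma_R'$, Lemma \ref{star} gives $|y'|=\kappa d_M(x')\le\kappa y+|x-x'|$. Thus
$$2|z-\zeta|\ge|x-x'|+y-|y'|\ge(1-\kappa)y\ge(1-\kappa)(R/16)^2 .$$
Inserting this, \eqref{upper} and \eqref{lower} in \eqref{error}, we get $|\phi-\Pi_N|\le CN^2e^{-N}\|\phi\|$ on $Y_N$, with $C$ independent of $N$ and $\phi$. \qed

\subsection{Proof of Theorem A}\label{proofA}

The expansion exists by Lemmas \ref{star} and \ref{asym}. Let $N_k:=4^kN_0$. The sets $Y_{N_k}$ are pairwise disjoint. Let $G_n$ be an outer function in $\Delta^+$ whose boundary modulus is $e^{N_k/2}$ on $Y_{N_k}$ for $0\le k\le n$, and $1$ elsewhere. Fix $z\in\Delta^+$ and let $\varpi$ be the harmonic measure of $\Delta^+$ at $z$. Its density with respect to arc length is bounded below, and $Y_N$ has length at least $\gamma/(32N)$. Hence, for some $c>0$ independent of $n$,
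$$\log|G_n(z)|=\sum_{k=0}^n\frac{N_k}2\,\varpi(Y_{N_k})\ge c\,(n+1).$$
The function $G_n\phi$ is bounded and holomorphic in $\Delta^+$, so $G_n(z)\phi(z)=\int G_n\phi\,d\varpi$. Now $|G_n(\phi-\Pi_{N_k})|\le\|\phi\|$ on $Y_{N_k}$ for $k\le n$, and $|G_n\phi|\le\|\phi\|$ on the rest of the circle. Therefore
\begin{equation}\label{summation}
\Big|\phi(z)-\frac1{G_n(z)}\sum_{k=0}^n\int_{Y_{N_k}}G_n\,\Pi_{N_k}\,d\varpi\Big|\le e^{-c(n+1)}\|\phi\| .
\end{equation}
The quantity subtracted from $\phi(z)$ is a linear form in $c_0,\dots,c_{N_n-1}$ whose coefficients do not depend on $\phi$. For $N\ge N_0$ take the largest $n$ with $N_n\le N$, and for $N<N_0$ take $w_{N,j}=0$. This proves (b) in $\Delta^+$, with $a=c/\log4$. The proof in $\Delta^-$ is symmetric.

If all the $c_j$ vanish, (b) shows that $\phi=0$ on $\Delta^+\cup\Delta^-$. Then $\phi$ vanishes on both components of the interior of $K_{M,r}$, and on $K_{M,r}$ by continuity. \qed

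\noindent{\bf Remark.} The size of the holes matters (compare \cite{GS}). Let $\alpha$ be the golden mean, let $x_n=p_n/q_n-\alpha$, and consider $\prod_nz/(z-x_n)$. For $|x_{n+1}|\le|z|\le|x_n|$, outside disks of radii $q_k^{-\tau}$ around the points $x_k$, this product is $O(e^{Cn-cn^2})$. So it is flat at $0$, and Theorem A fails on domains defined by a diophantine condition.

\subsection{Monogenic functions}

Let $M_j\uparrow+\infty$. The monogenic functions of \cite{CM} are the functions on $\bigcup_jC_{M_j}$ whose restriction to each $C_{M_j}$ is ${\cal C}^1$-holomorphic, with values in a Banach space which may depend on $j$.

\begin{cor}\label{monogenic}
Let $\cB(\alpha)<M$. A Banach-valued ${\cal C}^1$-holomorphic function on $C_M$ is determined by its radial asymptotic expansion at $e^{2\pi i\alpha}$. A monogenic function is determined by its expansion at any one point of $\bigcup_jC_{M_j}$.
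\end{cor}

\dimo Such a function is continuous on $C_M$ and holomorphic in the interior. The proof of Lemma \ref{asym} applies to Banach-valued functions, so the expansion exists. Suppose that it vanishes. Compose with $\omega\mapsto e^{2\pi i\omega}$ and with any continuous linear form, and apply Theorem A. The function then vanishes on both components of the interior of $C_M$, hence on $C_M$. For a monogenic function and a point of the unit circle, this applies to all large $M_j$. Points off the circle are covered by \cite[Corollary A]{MS2}. \qed

In particular, for a single small $z$, the numerical series which expands $H_\lambda(z)$ at one Brjuno multiplier determines $H_\lambda(z)$ on all of $C_M$, without any knowledge of the germ $F$.

\section{Circle maps and invariant curves with complex frequency}\label{nonlinear}

By the Remark above, to apply Theorem A we must solve the nonlinear problems on a whole sublevel set of $\cB$ near $\alpha$. The methods of this section are classical: Newton's scheme, in the form of Levi and Moser \cite{LM} for invariant curves, with truncations adapted to the frequency in the spirit of R\"ussmann \cite{Ru}. Complex frequencies are treated in \cite{Ri} for circle maps and in \cite{CMS} for standard-like maps. We give a complete proof because the exact domain matters.

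Fix a Brjuno number $\alpha$. For a $1$-periodic function $w$, let $\mean w$ be its mean and $|w|_s$ its supremum on $|\Im\theta|<s$. Given $\omega\in\C$, we write for any function $w$
$$w^\pm(\theta):=w(\theta\pm\omega/2),\qquad\nabla w:=w^+-w^-,\qquad\nu:=|\Im\omega|/2 .$$
Note that $|w^\pm|_s\le|w|_{s+\nu}$. The unknown $u$ will always be such that $u-\id$ is $1$-periodic with zero mean.

\subsection{The two equations}

\noindent{\bf Problem 1.} Let $f_t(x)$ be real-analytic near $\{0\}\times\R$, with $f_t(x+1)=f_t(x)+1$, $f_0(x)=x+\alpha$ and $\mean{\partial_tf_t|_{t=0}}\ne0$. We look for $v=(t,u-\id)$ such that
$$\cF(v):=u^+-f_t(u^-)=0,$$
that is, $f_t(u(\theta))=u(\theta+\omega)$. Here $\cF(0)=\omega-\alpha$.

\medskip
\noindent{\bf Problem 2.} Let $\Phi$ be as in Theorem C and let $n\ge2$. Finitely many steps of Birkhoff's normalization give analytic symplectic coordinates in which $\Phi(x,I)=(x',I')$ with
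\begin{equation}\label{bnf}
x'=x+\Omega_n(I)+O(I^n),\qquad I'=I+O(I^{n+1}),
\end{equation}
where $\Omega_n$ is the part of $\Omega$ of degree less than $n$ (see \cite{SM,Kr}). For an invariant circle, the cohomological equations involved have analytic solutions because $\log q_{k+1}=o(q_k)$. Write $I=\varrho^2$. The remainders in \eqref{bnf} are analytic in $(x,\varrho)$ and invariant under $(x,\varrho)\mapsto(x+c,-\varrho)$, where $c=1/2$ for a fixed point and $c=0$ for a circle.

Define $\zeta=\varrho+O(\varrho^3)$ by $x'-x-\alpha=b\zeta^2$, and use $(x,\zeta)$ as coordinates. The form $I'dx'-I\,dx$ is closed and vanishes on $\zeta=0$. So it has a primitive $S$ which vanishes on $\zeta=0$, is periodic in $x$, and is invariant under $(x,\zeta)\mapsto(x+c,-\zeta)$. Since $\partial_\zeta S=2b\zeta I'$, we get
$$S=S_n(x'-x)+O(\zeta^{2n+2}),\qquad\mbox{where}\quad S_n(\alpha)=0,\quad S_n'=\Omega_n^{-1}.$$
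For $\omega\ne\alpha$ near $\alpha$, choose a branch of $\zeta$ on $|x'-x-\omega|<|\omega-\alpha|/2$. There $S$ is a holomorphic function of $(x,x')$, with $\partial_1S=-I$ and $\partial_2S=I'$. Each derivative in $x$ or $x'$ lowers the order in $\zeta$ by at most two. Thus
\begin{equation}\label{derS}
\mbox{the derivatives of order $k\le3$ of $S-S_n(x'-x)$ are }O(|\omega-\alpha|^{n+1-k}).
\end{equation}
We look for $v=u-\id$ such that
$$\cF(v):=\big(\partial_1S(u^-,u^+)\big)^++\big(\partial_2S(u^-,u^+)\big)^-=0 .$$
This says that $\Phi$ preserves the curve $\theta\mapsto(u^+,\partial_2S(u^-,u^+))$ and acts on it by $\theta\mapsto\theta+\omega$. The area of this curve is
\begin{equation}\label{area}
A(\omega):=\mean{\partial_2S(u^-,u^+)\,(u')^+}.
\end{equation}
By \eqref{derS}, $\cF(0)=O(|\omega-\alpha|^n)$.

\begin{teorema}\label{kam}
In each problem there are $M>\cB(\alpha)$ and $r,s_1>0$ such that, for all $\omega\in K_{M,r}\setminus\{\alpha\}$, the equation $\cF=0$ has a solution with $u=u_\omega$ holomorphic on $|\Im\theta|<s_1$. It is real if $\omega$ is real (and, in Problem 2, $S$ is real). Moreover:
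\begin{enumerate}
\item[(i)] In Problem 1, $t=T(\omega)$ and $|u_\omega-\id|_{s_1}$ are $O(|\omega-\alpha|)$. The functions $T$ and $\omega\mapsto u_\omega(\theta)$, extended by continuity to $\alpha$, belong to $\cO(K_{M,r})$.
\item[(ii)] In Problem 2, $|u_\omega-\id|_{s_1}$ and $A(\omega)-\Omega_n^{-1}(\omega)$ are $O(|\omega-\alpha|^n)$. The function $A$ does not depend on the branch of $\zeta$ and, with $A(\alpha)=0$, it belongs to $\cO(K_{M,r})$.
\end{enumerate}
\end{teorema}

We treat both problems together. Let $m=1$ in Problem 1 and $m=2$ in Problem 2, and set
$$\|v\|_s:=|t|+|u-\id|_{s+m\nu}+|u'-1|_{s+m\nu},$$
where the term $|t|$ is absent if $m=2$. Fix $s_0>0$ such that the data are holomorphic and bounded for $|\Im x|<3s_0$ and small $t$ or $\zeta$. For $0<s\le s_0$ we call $v$ {\em $s$-admissible} if
$$\|v\|_s\le|\omega-\alpha|^{m-1/2}.$$
We also set
$$a:=\frac{\partial_tf_t(u^-)}{(u')^+}\quad\mbox{if }m=1,\qquad\qquad a:=\partial_1\partial_2S(u^-,u^+)\,(u')^-(u')^+\quad\mbox{if }m=2 .$$
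For $\omega$ near $\alpha$ the following bounds hold uniformly on the convex set of $s$-admissible $v$. The map $\cF$ is defined there, and its second derivative is bounded from $\|\cdot\|_s$ to $|\cdot|_s$; for $m=2$ this uses \eqref{derS}. The function $u'$ is close to $1$. If $m=1$, then $|a|_s$ and $1/\mean a$ are bounded. If $m=2$, then $a$ is close to $-1/b$ on $|\Im\theta|<s+\nu$.

\subsection{Small divisors}

Let $x_0\in E_M$ have the same partial quotients as $\alpha$ up to the index $k_0\ge1$, and let $q_k$ be the denominators of its convergents. By (A1),
$$\sum_{k\ge k_0}\frac{\log2q_{k+1}}{q_k}\le\Big(M-\sum_{k<k_0}\frac{\log a_{k+1}}{q_k}\Big)+\sum_{k\ge k_0}\frac{\log4q_k}{q_k}.$$
The sum in parentheses is a partial sum of $\cB(\alpha)$. We can therefore fix $k_0$ large and $M>\cB(\alpha)$ close to $\cB(\alpha)$ so that the left side is at most $s_0/360$ for all such $x_0$.

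Let $\omega=x+iy\in K_{M,r}$. There is $x_0\in E_M$ with
\begin{equation}\label{cone}
\kappa|x-x_0|\le|y|,\qquad|x_0-\alpha|\le2r ,
\end{equation}
for instance a point of $E_M$ nearest to $x$. If $r$ is small, the previous paragraph applies to $x_0$, by (A6). For an integer $l\ne0$ we have $|\sin\pi l\omega|^2=\sin^2\pi lx+\sinh^2\pi ly$. This shows that $|\sin\pi l\omega|$ is at least $\kappa\dist(lx_0,\Z)$ and at least $|\sinh\pi ly|$. Using the first bound when $\pi|ly|\le1$ and the second otherwise, we get
\begin{equation}\label{divisor}
|2\sin\pi l\omega|\ge\frac\kappa2\,\dist(lx_0,\Z)\,e^{2\pi|l|\nu}.
\end{equation}

Let $\Lambda_0\ge2q_{k_0}$ be a large constant, to be fixed below, and let $\Lambda_{j+1}:=\Lambda_j^{3/2}$. Let $k(j)\ge k_0$ be the least $k$ such that $2q_{k+1}>\Lambda_j$, and set
$$L_j:=q_{k(j)}\le\Lambda_j/2,\qquad\sigma_j:=\frac{30\log\Lambda_j}{L_j}\ge\frac1{\Lambda_j}.$$
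The numbers $\log\Lambda_j$ with $k(j)=k$ add up to at most $3\log2q_{k+1}$. Hence
\begin{equation}\label{loss}
\sum_j\sigma_j\le90\sum_{k\ge k_0}\frac{\log2q_{k+1}}{q_k}\le\frac{s_0}4 .
\end{equation}
Fix $j$ and drop it from the notation. For $w=\sum w_le^{2\pi il\theta}$ let
$$\cJ w:=\sum_{0<|l|<L}\frac{w_l\,e^{2\pi il\theta}}{2i\sin\pi l\omega},\qquad\cT w:=\sum_{|l|\ge L}w_l\,e^{2\pi il\theta}.$$
Then $\nabla\cJ w=\cJ\nabla w=w-\mean w-\cT w$. By (A3), $\dist(lx_0,\Z)\ge1/\Lambda$ for $0<|l|<L$. So \eqref{divisor} and Cauchy's estimates give, for $s>\sigma$,
\begin{equation}\label{ops}
|\cJ w|_{s+\nu}\le\frac2\kappa\Lambda^2|w|_s,\qquad|\cT w|_{s-\sigma}\le\Lambda^{-29}|w|_s,\qquad|w'|_{s-\sigma}\le\Lambda|w|_s .
\end{equation}

\subsection{Proof of Theorem \ref{kam}}

Below, $C$ denotes constants independent of $\Lambda_0$, $j$, $s$, $x_0$ and of $\omega$ near $\alpha$. Variations $\dot v$ of $v$ are required to preserve the condition $\mean{u-\id}=0$.

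\begin{lemma}\label{step}
Let $v$ be $s$-admissible, with $2\sigma<s\le s_0$, and let $\varepsilon:=|\cF(v)|_s$.
\begin{enumerate}
\item[(i)] There is $\dot v$ such that
$$\|\dot v\|_{s-\sigma}\le C\Lambda^5\varepsilon,\qquad|\cF(v)+D\cF(v)\dot v|_{s-\sigma}\le C\Lambda^5\varepsilon\,(\varepsilon+\Lambda^{-30}).$$
\item[(ii)] If $\cF(v)=0$, then every $\dot v$ satisfies
$$\|\dot v\|_{s-2\sigma}\le C\Lambda^5\big(|D\cF(v)\dot v|_s+\Lambda^{-30}\|\dot v\|_s\big).$$
\end{enumerate}
\end{lemma}

\dimo Write the variation of $u$ as $u'w$. Since $\mean{u'}=1$, the condition $\mean{u'w}=0$ determines the additive constant in $w$, and this constant is bounded by $C$ times the rest of $w$. We write $\cF$ for $\cF(v)$ and $\cF'$ for its derivative in $\theta$.

{\em Problem 1.} Differentiation gives
$$D\cF\,\dot v=(u')^+(\nabla w-a\dot t\,)+\cF'w^- .$$
For (i), let $e:=\cF/(u')^+$, $\dot t:=\mean e/\mean a$ and $w:=\cJ(a\dot t-e)+{\rm const}$. Then
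$$\cF+D\cF\,\dot v=\cF'w^--(u')^+\,\cT(a\dot t-e).$$
For (ii), let $g:=D\cF\,\dot v/(u')^+=\nabla w-a\dot t$. Then $\dot t=-\mean g/\mean a$ and $w=\cJ(g+a\dot t\,)+\cT w+{\rm const}$. In both cases \eqref{ops} gives the stated bounds.

{\em Problem 2.} Subtracting $w\cF'=w\,D\cF\,u'$ from $D\cF(u'w)$, we find
$$u'\,D\cF\,\dot v=\nabla(a\nabla w)+u'\cF'w .$$
For (i), let $e:=u'\cF$. Its mean equals that of $\frac d{d\theta}S(u^-,u^+)$, so $\mean e=0$. Let $p:=({\rm const}-\cJ e)/a$, with the constant chosen so that $\mean p=0$; this is possible because $\mean{1/a}$ is close to $-b$. Let $w:=\cJ p+{\rm const}$. Then $|p|_{s+\nu}\le C\Lambda^2\varepsilon$ and $|w|_{s+2\nu}\le C\Lambda^4\varepsilon$. Also
$$u'(\cF+D\cF\,\dot v)=u'\cF'w+\cT e-\nabla(a\cT p),$$
and \eqref{ops} gives (i). For (ii), let $g:=u'D\cF\,\dot v=\nabla(a\nabla w)$. Then
$$a\nabla w=\cJ g+\cT(a\nabla w)+{\rm const},$$
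where the constant is determined by $\mean{\nabla w}=0$. Hence
$$|\nabla w|_{s+\nu-\sigma}\le C\big(\Lambda^2|g|_s+\Lambda^{-29}\|\dot v\|_s\big).$$
We conclude by writing $w=\cJ\nabla w+\cT w+{\rm const}$ and using \eqref{ops} again. \qed

\noindent{\em Existence.} Start from $v_0=0$. Let $v_{j+1}:=v_j+\dot v_j$, where $\dot v_j$ is given by Lemma \ref{step}(i) with index $j$, on the strip of width $s^{(j)}:=s_0-\sum_{i<j}\sigma_i\ge3s_0/4$. As long as the iterates are admissible, Taylor's formula shows that the errors $\varepsilon_j:=|\cF(v_j)|_{s^{(j)}}$ satisfy
\begin{equation}\label{rec}
\varepsilon_{j+1}\le C\Lambda_j^{10}\,\varepsilon_j\,(\varepsilon_j+\Lambda_j^{-30}).
\end{equation}
Fix $\Lambda_0$ with $\Lambda_0^5\ge2C$. If $\varepsilon_0\le\Lambda_0^{-30}$, then \eqref{rec} gives by induction
$$\varepsilon_j\le\varepsilon_0(\Lambda_0/\Lambda_j)^{30}.$$
The norms of the corrections then add up to $O(\varepsilon_0)$. Since $\varepsilon_0=O(|\omega-\alpha|^m)$, for small $r$ the condition on $\varepsilon_0$ holds and all the iterates are admissible. They converge to a solution $v(\omega)$ with $\|v(\omega)\|_{s_1}=O(\varepsilon_0)$, where $s_1:=3s_0/4$. This gives the estimates of the theorem; for $A$ use \eqref{derS} and \eqref{area}. If the data are real, so are the iterates.

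\smallskip
\noindent{\em Uniqueness.} Let $v$ and $v+\dot v$ be two $s_1$-admissible solutions. Then $|D\cF(v)\dot v|_s\le C\|\dot v\|_s^2$ for $s\le s_1$. Let now $\varepsilon_j$ be the norm of $\dot v$ for the width $s_1-2\sum_{i<j}\sigma_i$, which is at least $s_0/4$ by \eqref{loss}. By Lemma \ref{step}(ii) these numbers satisfy \eqref{rec}; we take $C$ there large enough for both uses. For small $r$ we have $\varepsilon_0\le\Lambda_0^{-30}$. So $\varepsilon_j\to0$ and $\dot v=0$. In particular $v(\omega)$ does not depend on the choice of $x_0$ in \eqref{cone}.

\smallskip
\noindent{\em Regularity.} Away from $\alpha$ the question is local, so we may fix the branch of $\zeta$. Let $\omega_i\to\omega\ne\alpha$ in $K_{M,r}$. By Montel's theorem the $v(\omega_i)$ form a normal family. Every limit is an $s_1$-admissible solution for $\omega$, so it equals $v(\omega)$. This proves continuity away from $\alpha$, and continuity at $\alpha$ follows from the estimates.

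At an interior point of $K_{M,r}$ we can choose $x_0$ so that the first inequality in \eqref{cone} is strict. The same $x_0$, and hence the same $L_j$ and $\sigma_j$, then serve for all nearby $\omega$. The iterates are holomorphic in $\omega$ there and converge uniformly, so the limit is holomorphic.

Finally, changing the branch of $\zeta$ replaces $S(x,x')$ by $S(x+c,x'+c)$. By uniqueness it replaces $u$ by $u(\cdot+c)-c$, and this leaves \eqref{area} unchanged. \qed

\section{Rotation numbers and Birkhoff normal forms}\label{rigidity}

The sets $K_{M,r}$ increase with $M$ and $r$. So, when we compare two maps, we may use the same $M$ and $r$ for both.

\subsection{Proof of Theorem B}

We shall use Arnol'd's complex rotation number. For $\Im t>0$, glue the two sides of the annulus $\{0\le\Im z\le\Im t\}/\Z$ by $f+t$. The result is a torus $\C/(\Z+\tau_f(t)\Z)$, in which the circle $\R/\Z$ corresponds to the period $1$. The function $\tau_f$, with values in $\C/\Z$, is holomorphic in the upper half-plane \cite{Ri}. Buff and Goncharuk \cite{BG} proved the following for every analytic circle diffeomorphism.

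\begin{quote}
{\em The function $\tau_f$ extends continuously to $\R$. If $\rot(f+t)$ is irrational, then $\tau_f(t)=\rot(f+t)$ modulo $1$. If $\rot(f+t)=p/q$, then $\tau_f(t)$ lies in a closed disk tangent to $\R/\Z$ at $p/q$.}
\end{quote}

In particular, $\tau_f(t)=\rot(f+t)$ modulo $1$ whenever $t$ and $\tau_f(t)$ are real.

Let $\alpha=\rot(f)$ and let $\psi$ be an analytic diffeomorphism with $f(\psi(x))=\psi(x+\alpha)$. The family $f_t:=\psi^{-1}\circ(f+t)\circ\psi$ has $\partial_tf_t>0$, so Theorem \ref{kam}(i) applies. It gives $T=T_f\in\cO(K_{M,r})$ with $\rot(f+T(\omega))=\omega$ for real $\omega\in K_{M,r}$. Let $\hat T=\sum_{j\ge1}c_j(\omega-\alpha)^j$ be its expansion on $K^*$; the $c_j$ are real. The function $\rot(f+t)=\rot(f_t)$ is nondecreasing and $|\rot(f_t)-\alpha|\le C|t|$. Hence $c_1>0$.

\smallskip
\noindent{\em The expansion.} Let $\hat\omega(t)$ be the formal inverse of $\hat T$, and let $\omega_N(t)$ be its part of degree at most $N$, with $N\ge1$. For small $t\ne0$, Lemma \ref{star}(iii) provides real points $\omega_\pm\in K^*$ with
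$$|t|^N\le\pm(\omega_\pm-\omega_N(t))\le2|t|^N .$$
Then $T(\omega_\pm)=t+c_1(\omega_\pm-\omega_N(t))+O(t^{N+1})$, so $T(\omega_-)<t<T(\omega_+)$. By monotonicity $\omega_-\le\rot(f+t)\le\omega_+$. Thus $\hat\omega$ is the asymptotic expansion of $\rot(f+t)$.

\smallskip
\noindent{\em The link with $\tau_f$.} Let $\omega=\alpha+iy$ with $y>0$ small. Then $\Im T(\omega)>0$, because $c_1>0$. The map $U:=\psi\circ u_\omega$ is close to $\psi$ on a fixed strip. So $U^{-1}$ is defined on a fixed strip around $\R$, and
$$U^{-1}(x+1)=U^{-1}(x)+1,\qquad U^{-1}(f(x)+T(\omega))=U^{-1}(x)+\omega .$$
Hence $dU^{-1}$ is a holomorphic form on the glued torus, with periods $1$ and $\omega$. This means that
\begin{equation}\label{tauT}
\tau_f\big(T_f(\alpha+iy)\big)=\alpha+iy\pmod1 .
\end{equation}

\smallskip
\noindent{\em Proof of (a).} By hypothesis $f$ and $g$ have the same series $\hat\omega$, hence the same $\alpha$ and $\hat T$. By Theorem A, $T_f=T_g$. By \eqref{tauT}, $\tau_f=\tau_g$ along a nonconstant path in the upper half-plane. So they agree on the whole half-plane, and on $\R$ by continuity. If one of $\rot(f+t)$, $\rot(g+t)$ is irrational, then $\tau_f(t)=\tau_g(t)$ is real and the two rotation numbers differ by an integer. Otherwise both are rational. The continuous function $\rot(f+t)-\rot(g+t)$ therefore takes only rational values. It is constant, and it vanishes at $t=0$.

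\smallskip
\noindent{\em Proof of (b).} If $\hat\omega$ converges, so does $\hat T$. Theorem A, applied to $T-\hat T$ with a smaller $r$, gives $T=\hat T$. By \eqref{tauT}, $\tau_f=\hat\omega$ modulo $1$ on a half-disk centered at $0$. So $\tau_f$ is real on an interval around $0$, and on this interval $\rot(f+t)=\hat\omega(t)$.

In particular $\rot(f+t)$ is strictly increasing near $0$. Choose a small $t$ with $\rot(f+t)=p/q$. The function $(f+t)^q-\id-p$ has a zero. If it were not identically zero, it would still have a zero for all nearby parameters on one side of $t$, and there would be a plateau. So $(f+t)^q=\id+p$. If $f$ is entire, it is then injective on $\C$, and hence it is a translation. \qed

\subsection{Proof of Theorem C}

Let $\Phi$ be one of the two maps. Let $A_n$ be the area function given by Theorem \ref{kam}(ii) in the coordinates \eqref{bnf} of order $n$. For the real $\omega$ considered in Theorem C the function $S$ is real (for a fixed point we take $\zeta>0$), so the solution is a real-analytic invariant curve.

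We claim that $A_n(\omega)=A_2(\omega)$ for all such $\omega$ near $\alpha$ at which both are defined. By Theorem \ref{kam}(ii), after rescaling $I$ by $\omega-\alpha$, each of the two curves is ${\cal C}^1$-close to a circle $I={\rm const}$ in its own coordinates. So both are graphs over $x$ in the coordinates of order $2$. The dynamics on each is minimal, hence they are equal or disjoint. If they were disjoint, the twist $\partial x'/\partial I\ne0$ would make the two induced circle maps strictly ordered. Strictly ordered circle homeomorphisms cannot have the same irrational rotation number. So the curves coincide, and the claim follows because the changes of coordinates preserve area.

By Lemma \ref{star}(iii), the points $\omega\in K^*$ to which the claim applies accumulate at $\alpha$. Along them
$$A_2(\omega)=\Omega_n^{-1}(\omega)+O(|\omega-\alpha|^n).$$
Since $n$ is arbitrary, the asymptotic expansion of $A_2\in\cO(K_{M,r})$ is the formal inverse $\Omega^{-1}$. This series is the same for $\Phi_1$ and $\Phi_2$. By Theorem A, their area functions coincide on $K_{M,r}$. \qed

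\section{Appendix. Continued fractions}

Let $x=[a_0,a_1,\dots]$ be irrational, with convergents $p_n/q_n$. The following facts are classical, see \cite{Kh}.

\begin{enumerate}
\item[(A1)] $q_{n+2}\ge2q_n$ and $a_{n+1}q_n\le q_{n+1}\le2a_{n+1}q_n$. Hence $\sum_n(\log4q_n)/q_n$ converges uniformly in $x$, and $\cB(x)$ is finite if and only if $\sum_n(\log q_{n+1})/q_n$ is finite.
\item[(A2)] $1/(2q_nq_{n+1})<|x-p_n/q_n|<1/(q_nq_{n+1})$.
\item[(A3)] $\dist(lx,\Z)>1/(2q_n)$ for all integers $l$ with $0<|l|<q_n$.
\item[(A4)] If $|x-p/q|<1/(2q^2)$, then $p/q$ is a convergent of $x$.
\item[(A5)] A rational number has exactly two expansions, of the forms $[c_0,\dots,c_k]$ and $[c_0,\dots,c_k-1,1]$. Hence, if $p_n/q_n$ is also a convergent of another irrational $x'$, then $x$ and $x'$ have the same partial quotients up to the index $n-2$.
\item[(A6)] For each $n$, all irrationals close enough to $x$ have the same partial quotients as $x$ up to the index $n$.
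\end{enumerate}

\end{document}
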